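\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\Heis}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle#1\rangle}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Av}{\operatorname{Av}}

\title{Symmetry and non-degeneracy for extremal functions in Gagliardo-Nirenberg inequalities on Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp bound on the number of zero modes of an extremal function in the family of Gagliardo-Nirenberg inequalities associated with R\'enyi entropy powers. Outside a short interval of exponents, this number is at most $Q+1$, where $Q$ is the dimension read on the scaling of the inequality. The bound allows arbitrary weights and requires neither a curvature condition nor an explicit solution. On Heisenberg groups it leaves no room for symmetry breaking. We deduce that extremal functions are cylindrically symmetric and non-degenerate in every dimension, including the first Heisenberg group, with a corresponding result on all Carnot groups of corank one. The logarithmic Sobolev and Sobolev inequalities are covered. We also prove the symmetry of the ground states of the nonlinear Schr\"odinger equation on $\Heis^n$ for all $n\ge2$ and all subcritical powers. The main tool is an identity for the fourth variation in the pressure variable.
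\end{abstract}

\section{A family of interpolation inequalities on Heisenberg groups}\label{Sec:Intro}

Given a nonzero skew-symmetric $d\times d$ matrix $J$, let $\G=\R^d\times\R$ be endowed with the product and the left-invariant gradient
\[
(z,t)\,(z',t')=(z+z',\,t+t'+Jz\cdot z')\,,\qquad\nabla=\nabla_z+Jz\,\partial_t\,.
\]
These are the Carnot groups of corank one. The Heisenberg group $\Heis^n$ corresponds to $d=2n$ and $J^2=-\mathrm{Id}$. We write $\Delta=\nabla\cdot\nabla$. The dilations $(z,t)\mapsto(\lambda z,\lambda^2t)$ define the \emph{homogeneous dimension}
\[
Q=d+2=\dim\G+1\,.
\]
For $2\le r<q\le2^*:=2Q/(Q-2)$, consider the \emph{Gagliardo-Nirenberg inequalities}
\begin{equation}\label{GN}
\|w\|_q\le\mathsf C\,\|\nabla w\|_2^\vartheta\,\|w\|_r^{1-\vartheta}\qquad\forall\,w\in\mathrm H\,,
\end{equation}
where $\vartheta$ is fixed by scaling and $\mathrm H$ consists of the real functions in $\mathrm L^q\cap\mathrm L^r$ with gradient in $\mathrm L^2$. The condition $w\in\mathrm L^r$ is dropped if $q=2^*$. Our main concern is the family
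\begin{equation}\label{family}
q=2p\,,\quad r=p+1\,,\quad1<p\le p_\star:=\frac Q{Q-2}\,,\quad\vartheta=\frac{Q\,(p-1)}{p\,\big(Q+2-p\,(Q-2)\big)}\,.
\end{equation}
By the case $p=1$ we mean its limit, the \emph{logarithmic Sobolev inequality}
\begin{equation}\label{LS}
\int w^2\log w^2\le\frac Q2\,\log\Big(\mathsf C\int|\nabla w|^2\Big)\quad\mbox{if}\quad\|w\|_2=1\,,
\end{equation}
for which we set $q=r=2$. Constants are always optimal. An \emph{extremal function} is a nonzero multiple of a nonzero function which achieves equality. After a multiplication and a dilation, it is a positive solution of
\begin{equation}\label{EL}
-\Delta w=F(w)\,,\qquad F(w)=\begin{cases}w^{q-1}-w^{r-1}&\mbox{if }2<q<2^*,\\ w^{q-1}&\mbox{if }q=2^*,\\ w\log w&\mbox{in case \eqref{LS}.}\end{cases}
\end{equation}

Let $U_J$ be the identity component of the group of orthogonal matrices commuting with $J$. We say that $w$ is \emph{symmetric} if, after a left translation, $w(Oz,\pm t)=w(z,t)$ for all $O\in U_J$. On $\Heis^n$ we have $U_J=U(n)$, and this means that $w$ depends only on $|z|$ and $|t|$. Let $\ker L$ be the space of weak solutions in $\mathrm H$ of
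\[
L\phi:=-\Delta\phi-F'(w)\,\phi=0\,.
\]
We say that $w$ is \emph{non-degenerate} if $\ker L$ is spanned by the $d+1$ derivatives of $w$ along left translations, to which one adds $\frac{Q-2}2\,w+Y_0w$ if $q=2^*$. Here $Y_0=z\cdot\nabla_z+2\,t\,\partial_t$.

\begin{theorem}\label{Thm:Main}
Let $\G$ be a Carnot group of corank one, for instance $\Heis^n$ with $n\ge1$, and assume that
\begin{equation}\label{range}
1\le p\le\frac{Q+1}{Q-1}\qquad\mbox{or}\qquad p=p_\star\,.
\end{equation}
Then every extremal function is symmetric and non-degenerate.
\end{theorem}

On $\Heis^n$ with $n\ge2$, symmetry holds without any restriction on the exponent, and also for a second family.

\begin{theorem}\label{Thm:All}
Let $\G=\Heis^n$ with $n\ge2$. Extremal functions are symmetric for every $p\in[1,p_\star]$. The same is true in~\eqref{GN} for $r=2$ and every $q\in(2,2^*)$, that is, for the ground states of $-\Delta w+w=w^{q-1}$. For these ground states, $\dim\ker L\le2n+3$.
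\end{theorem}

For $p>1$, Theorem~\ref{Thm:Main} follows from a result in which no group appears. Let $X$ be a manifold and $\nabla$ any $d$-tuple of smooth vector fields on $X$. Compute the three norms in~\eqref{GN} with respect to three arbitrary measures with positive continuous densities, and let $Q>2$ be any real number. Given a smooth $w>0$ whose three norms are finite and nonzero, let $\mathcal A$ be the algebra of bounded, locally Lipschitz functions $f$ with $w\,\nabla f\in\mathrm L^2$. (The $\mathrm L^r$ norm is ignored if $\vartheta=1$.) Assume that $f=1$ minimizes
\[
\mathcal J[f]:=\vartheta\,\log\|\nabla(wf)\|_2+(1-\vartheta)\,\log\|wf\|_r-\log\|wf\|_q
\]
on $\mathcal A\setminus\{0\}$. The kernel $\mathcal N\subset\mathcal A$ of the second variation of $\mathcal J$ at $1$ contains the constants. We call $\dim\mathcal N-1$ the \emph{nullity} of $w$.

\begin{theorem}\label{Thm:Nullity}
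In this setting, assume that~\eqref{family} and~\eqref{range} hold. Then the nullity of $w$ is at most $Q+1$. If $d<Q$, it is strictly less than $Q+1$.
\end{theorem}

The bound is attained in the Euclidean space $\R^Q$, by translations and dilations. On $\G$, translations and dilations already produce $Q$ zero modes, and a broken rotation would produce one too many.

\medskip In the Euclidean space, the extremal functions for~\eqref{family} were found by M.~Del Pino and J.~Dolbeault~\cite{DD}. With Caffarelli-Kohn-Nirenberg weights, J.~Dolbeault, M.J.~Esteban, M.~Loss and M.~Muratori~\cite{DELM} determined the exact range of symmetry, following~\cite{DEL} for $p=p_\star$. Their proof goes beyond the reach of moving planes and Schwarz symmetrization. It uses a Bochner formula and the fact that the pressure $w^{1-p}$ of the radial solution is a polynomial. On $\Heis^n$, the Ricci curvature is not bounded from below and no subcritical solution is explicit. We keep the pressure variable of~\cite{DELM}, but measure it relative to the unknown extremal function. Theorem~\ref{Thm:Nullity} applies to the weights of~\cite{DELM}, on both sides of the Felli-Schneider curve, with $Q$ equal to the artificial dimension of that paper.

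On $\Heis^n$, the case $p=p_\star$ of Theorem~\ref{Thm:Main} is known: see D.~Jerison and J.M.~Lee~\cite{JL}, and also~\cite{FL,MU}. For groups of Heisenberg type we refer to~\cite{GV2,Yang}. These results rely on an explicit solution, which is not available for a general $J$. Moving planes apply once a rotational symmetry is assumed~\cite{BP,GV2}.

The closest work is that of Z.~Lv, Z.~Tang, B.~Zhang and Y.~Zhang~\cite{LTZZ}, who treat $r=2$ on $\Heis^n$. They obtain symmetry if $n\ge2$ and $q\ge2+4/(4n-3)$. For very large $n$ (their explicit threshold is $2^{2^{4096}}$) they obtain symmetry, non-degeneracy and uniqueness for all $q$. The following scheme is theirs: expand the inequality to fourth order, average over the unit sphere of the kernel, exclude equality by a rank argument, and compare with the dimension of an orbit. It gives $\dim\ker L<N+1$, where
\[
N:=\frac{2q}{q-2}\ge Q\,.
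\]
For related expansions see~\cite{Frank,FP}. Since $N\to\infty$ as $q\to2$, this bound deteriorates away from the critical exponent. Our contribution is to replace $N$ by $Q$. For this we keep track of the constraint imposed by scaling and add to the test functions a term which couples all zero modes. If $p=p_\star$, then $N=Q$ and our computation is equivalent to that of~\cite{LTZZ}.

We do not prove uniqueness, and our results concern extremal functions rather than all positive solutions of~\eqref{EL}. On $\Heis^1$, the interval $5/3<p<2$ and the family $r=2$ are not covered.

In Section~\ref{Sec:Zero} we reduce symmetry to a count of zero modes. Section~\ref{Sec:Strategy} carries out the count for $r=2$ and for~\eqref{LS}, where the computation is short. Section~\ref{Sec:Pressure} contains the main identity and the proofs of the three theorems. Both sections need the zero modes to be admissible test functions. This is checked in Section~\ref{Sec:Reg} (see Proposition~\ref{Prop:Reg}).

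\section{Zero modes and symmetry}\label{Sec:Zero}

We start with the second variation of~\eqref{GN}. Let $\av\cdot_0$ and $\av\cdot_1$ denote averages with respect to the probability measures obtained by normalizing $w^q$ and $w^r$ times the corresponding reference measures. If $\vartheta=1$, we set $\av\cdot_1=\av\cdot_0$. Variances and covariances always refer to $\av\cdot_0$. Let
\[
M:=1-\vartheta\,,\qquad\mathcal E(f,g):=\frac\vartheta{\|\nabla w\|_2^2}\int w^2\,\nabla f\cdot\nabla g\,,\qquad\mathcal E(f):=\mathcal E(f,f)\,.
\]
From $|\nabla(wf)|^2=w^2|\nabla f|^2+\nabla w\cdot\nabla(wf^2)$ and $\mathcal J'[1](f^2)=0$, we find that the inequality $\mathcal J[f]\ge\mathcal J[1]$ reads
\begin{equation}\label{GNf}
E(f):=\vartheta\,\frac{\|\nabla(wf)\|_2^2}{\|\nabla w\|_2^2}=\mathcal E(f)+\av{f^2}_0-M\av{f^2}_1\ge\vartheta\,\av{|f|^q}_0^{\frac2{q\vartheta}}\,\av{|f|^r}_1^{-\frac{2M}{r\vartheta}}\,.
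\end{equation}
The second variation at $1$ is
\begin{equation}\label{J2}
\mathcal J''(h,g)=\mathcal E(h,g)-(q-2)\av{hg}_0+M(r-2)\av{hg}_1+\lambda_0(h)\av g_0-M\lambda_1(h)\av g_1\,,
\end{equation}
where
\[
\lambda_0(h)=q\av h_0-\tfrac2\vartheta\big(\av h_0-M\av h_1\big)\,,\qquad\lambda_1(h)=r\av h_1-\tfrac2\vartheta\big(\av h_0-M\av h_1\big)\,.
\]
If $w$ solves~\eqref{EL}, the first three terms of~\eqref{J2} are the weak form of $\int wg\,L(wh)/\int w^q$.

Now let $w$ be a positive extremal function on $\G$. By Proposition~\ref{Prop:Reg}, it is smooth and tends to $0$ at infinity. Let $\mathcal T$ be the space of the functions $Yw/w$, where $Y$ is a generator of the isometry group $\G\rtimes U_J$.

\begin{lemma}\label{Lem:Count}
We have $\dim\mathcal T\ge Q-1$. In case of equality, $w$ is symmetric and $\mathcal T$ is generated by the translations. If $\G=\Heis^n$ with $n\ge2$, then $w$ is symmetric as soon as $\dim\mathcal T\le Q+1$.
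\end{lemma}

\begin{proof}
The stabilizer $G_w$ of $w$ in $\G\rtimes U_J$ preserves the compact set where $w$ is maximal, hence is compact. It acts by affine maps of $\R^{d+1}$ and therefore has a fixed point. After a translation, $G_w\subset U_J$ and
\[
\dim\mathcal T=Q-1+\dim(U_J/G_w)\,.
\]
In particular, $G_w=U_J$ if $\dim\mathcal T=Q-1$.

Assume that $w$ is invariant under the rotations $e^{\theta J}\in U_J$. We prove that it is even in $t$ by the reflection method of~\cite{Lopes}. For such functions, $|\nabla w|^2=|\nabla_zw|^2+|Jz|^2|\partial_tw|^2$. By concavity of the logarithm, $w$ minimizes $\int(\frac12|\nabla w|^2+\frac1r|w|^r)$ with $\int|w|^q$ fixed, and every minimizer is extremal. Here $\frac1r|w|^r$ is replaced by $0$ if $q=2^*$ and by $-\frac12w^2\log|w|$ in case~\eqref{LS}. Translate in $t$ so that $\{t=0\}$ bisects $\int w^q$. The two even extensions of $w$ are then minimizers. They solve~\eqref{EL}, because each agrees with $w$ on a half-space. Since $\Delta_z+|Jz|^2\partial_t^2$ is elliptic on the connected dense set $\{Jz\ne0\}$, they are equal to $w$ by unique continuation~\cite{Ar}.

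Finally, let $\G=\Heis^n$ and $\dim(U(n)/G_w)\le2$. The isometry group of a connected manifold of dimension at most two has dimension at most three. If $n\ge3$, the simple group $SU(n)$ therefore acts trivially on $U(n)/G_w$, and $w$ is radial in $z$. If $n=2$, the Lie algebra of $G_w$ is $\mathfrak{su}(2)$ or contains $J$, since $\mathfrak{su}(2)$ has no subalgebra of dimension two. In both cases $w$ is invariant under $e^{\theta J}$, so we may assume that it is even in $t$. We conclude as in~\cite[Proposition~3.2]{LTZZ}. For $O\in O(4)$, the function $w_O(z,t)=w(Oz,t)$ has the same norms as $w$, because the cross term in $|\nabla w_O|^2$ is odd in $t$. It is thus extremal and solves~\eqref{EL}. The part of this equation which is odd in $t$ is $\partial_t(Jz\cdot\nabla_zw_O)=0$. Hence $w_O(e^{\theta J}z,t)-w_O(z,t)$ is independent of $t$, and it vanishes by the decay of $w$. As $O$ is arbitrary, $w$ is radial in $z$.
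\end{proof}

We shall denote by $\Av$ the average over $a\in\mathbb S^{k-1}$ and use, for $x,y\in\R^k$,
\begin{equation}\label{sphere}
\Av\,(a\cdot x)^2=\frac{|x|^2}k\,,\qquad\Av\,(a\cdot x)^3(a\cdot y)=\frac{3\,|x|^2\,x\cdot y}{k\,(k+2)}\,.
\end{equation}
We also set $\kappa:=N-Q$.

\section{The strategy for counting zero modes when $r=2$}\label{Sec:Strategy}

In this section $w$ is an extremal function on $\G$ which solves~\eqref{EL}. We write $\av\cdot=\av\cdot_0$ and $s=q-1$.

First let $r=2<q<2^*$, so that $\vartheta=Q/N$. With $A=\av{|f|^q}^{2/q}$ and $Z=\av{f^2}_1/A$, inequality~\eqref{GNf} becomes
\begin{equation}\label{r2}
\mathcal E(f)+\av{f^2}-A\ge A\,\big(\vartheta Z^{-M/\vartheta}+MZ-1\big)=A\,\Big(\frac M{2\vartheta}\,(Z-1)^2+O(|Z-1|^3)\Big)\,.
\end{equation}
The right-hand side is the gain due to scaling. We set
\[
\mathsf E:=\frac{\mathcal E}{q-2}\,,\qquad\Lambda(g):=\frac{\av g-\av g_1}{q-2}\,,\qquad\varpi:=\frac{M(q-2)}{2\vartheta}=\frac{2\kappa}{Q\,(N-2)}\,.
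\]

In case~\eqref{LS} we have $s=1$ and $\av{\log w}=\|\nabla w\|_2^2/\|w\|_2^2=Q/4$. We set $\mathsf E(f):=\av{|\nabla f|^2}$, $\Lambda(g):=\Cov(\log w,g)$ and $\varpi:=2/Q$. In this case only, $\mathcal A$ denotes the locally Lipschitz functions with $\mathsf E(f)<\infty$ and finite moments of all orders. Since
\begin{equation}\label{gslog}
\|\nabla(wf)\|_2^2=\|w\|_2^2\,\big(\mathsf E(f)+\av{f^2\log w}\big)\,,
\end{equation}
inequality~\eqref{LS} becomes, with $\delta=(\mathsf E(f)+\Lambda(f^2))/\av{f^2}$,
\begin{equation}\label{log}
\mathsf E(f)-\frac12\Big\langle f^2\log\frac{f^2}{\av{f^2}}\Big\rangle\ge\av{f^2}\Big(\delta-\frac Q4\log\big(1+\tfrac4Q\,\delta\big)\Big)=\av{f^2}\big(\varpi\,\delta^2+O(|\delta|^3)\big)\,.
\end{equation}

In both cases, the choice $f=1+\eps g$ gives
\begin{equation}\label{order2}
\mathsf Q(g):=\mathsf E(g)-\Var g\ge4\,\varpi\,\Lambda(g)^2\qquad\forall\,g\in\mathcal A\,.
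\end{equation}
Let $\mathcal Z_0$ be the space of the $h\in\mathcal A$ such that $\mathsf E(h,g)=\av{hg}$ for all $g\in\mathcal A$. The powers of such a function belong to $\mathcal A$ by Proposition~\ref{Prop:Reg}.

\begin{proposition}\label{Prop:r2}
We have $\dim\mathcal Z_0\le Q-1$ in case~\eqref{LS}, and $\dim\mathcal Z_0\le Q+1$ if $r=2<q<2^*$.
\end{proposition}

\begin{proof}
Let $h\in\mathcal Z_0$ with $\av{h^2}=1$. Then $\av h=0$, and $\Lambda(h)=0$ by~\eqref{order2}. The test function $h^3$ gives $\mathsf Q(h^2)=\frac13\av{h^4}+1$. Take $f=1+\eps h+\eps^2\psi$ with $\psi\in\mathcal A$ and $\av\psi=0$. The left-hand side of~\eqref{r2} divided by $q-2$, and that of~\eqref{log}, are equal to
\[
-\frac s3\,\av{h^3}\,\eps^3+\Big(\mathsf Q(\psi)-s\av{h^2\psi}-\frac{s(s-2)}{12}\av{h^4}+\frac{s^2}4\Big)\eps^4+O(\eps^5)\,.
\]
For~\eqref{log} we use $(1+x)^2\log(1+x)^2=2x+3x^2+\frac23x^3-\frac16x^4+O(|x|^5)$, which holds uniformly on $\R$. Both $(1-Z)/(q-2)$ and $\delta$ are equal to $\eps^2\,(1+\Lambda(h^2+2\psi))+O(\eps^3)$. As $\eps$ has either sign, $\av{h^3}=0$, and
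\begin{equation}\label{order4}
\mathsf Q(\psi)-s\Cov(h^2,\psi)-\frac{s(s-2)}{12}\av{h^4}+\frac{s^2}4\ge\varpi\,\big(1+\Lambda(h^2+2\psi)\big)^2\qquad\forall\,\psi\in\mathcal A\,.
\end{equation}

Let $h_1,\dots,h_k\in\mathcal Z_0$ be orthonormal, $h_a=\sum a_ih_i$ and $S=\sum h_i^2$. We apply~\eqref{order4} to $h_a$ and
\[
\psi_a=\frac q4\,h_a^2-\gamma\,S\,,\qquad\gamma=\frac{3s+1}{4\,(k+2)}\,.
\]
The terms of the left-hand side which do not contain $\gamma$ add up to
\[
\frac{(3s+1)^2}{16}-\frac{(3s+1)(5s-1)}{48}\,\av{h_a^4}\,.
\]
We average with~\eqref{sphere} and use Jensen's inequality on the right-hand side. With $u=\frac q{2k}-\gamma$ and $u'=u-\frac{s-1}{4k}$, we get
\begin{equation}\label{avr2}
\frac\gamma2\,\big(3s+1-(s-1)k\big)\ge\frac{\gamma(s-1)}{4k}\Var S+\gamma\,u\,\mathsf Q(S)+\varpi\,\big(1+2u'\Lambda(S)\big)^2\,.
\end{equation}
Assume that $u>0$ and $|u'|\le u$. By~\eqref{order2} and a minimization over $\Lambda(S)$, the right-hand side is at least $\varpi\gamma u/(\gamma u+u'^2)\ge\varpi\gamma/(\gamma+u)$. Hence
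\begin{equation}\label{kbound}
3s+1-(s-1)\,k\ge4\,\varpi\,k/q\,.
\end{equation}

Let $q>2$ and suppose that we can take $k=Q+2$. Then $u=\frac{(s-1)(2N-k)}{4k(k+2)}>0$. Since $3s+1=(s-1)(N+1)$, inequality~\eqref{avr2} implies $k\le N+1$. Thus $4N\ge3k+2$, which is the condition $|u'|\le u$. Now~\eqref{kbound} reads $(\kappa-1)\,QN\ge\kappa\,(Q+2)(N-2)$, that is, $QN+2\kappa^2-4\kappa\le0$. This is false.

In case~\eqref{LS}, suppose that we can take $k=Q$. Then $u'=u>0$ and~\eqref{kbound} is an equality. Consequently $\Lambda(h_a^2+2\psi_a)$ is independent of $a$, and $\psi_a$ achieves equality in~\eqref{order4} for each $a$. We differentiate~\eqref{order4} at $\psi_a$ in a direction $g\in C_c^\infty$ and find that
\[
\mathsf Q(h_a^2,g)-\Cov(h_a^2,g)=2\,\av g-2\,\av{|\nabla h_a|^2g}
\]
is independent of $a$. So is $|\nabla h_a|^2$, which has mean $1$. At some point, the linear map $a\mapsto\nabla h_a$ is therefore injective from $\R^Q$ to $\R^d$. This contradicts $d<Q$.
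\end{proof}

\section{The fourth variation in the pressure variable}\label{Sec:Pressure}

We now work in the setting of Theorem~\ref{Thm:Nullity} and assume~\eqref{family}. The zero mode due to scaling was only used through~\eqref{r2} in Section~\ref{Sec:Strategy}. Here it has to be treated on the same footing as the others. Let
\[
\beta:=\frac1{p-1}=\frac{N-2}2\,,\quad D:=N+\kappa\,,\quad\omega:=\kappa\,(\kappa-1)\,,\quad\mu:=\frac2{N\,(D-2)}\,.
\]
Then
\[
\beta q=N\,,\qquad\beta r=N-1\,,\qquad\vartheta=\mu\beta Q\,,\qquad M=\mu\kappa\,(N-1)\,.
\]
Condition~\eqref{range} means $\kappa\ge1$ or $\kappa=0$, that is, $\omega\ge0$. We define a measure $\nu$ by $\beta\,\mathcal E(f,g)=\int\nabla f\cdot\nabla g\,d\nu$.

Since $\lambda_0(1)\ne0$, the dimension of $\mathcal Z:=\mathcal N\cap\ker\lambda_0$ is the nullity of $w$. For $\xi\in\mathcal Z$, let $\tau=\tau(\xi):=\beta\lambda_1(\xi)=(N-1)\av\xi_1-N\av\xi_0$. The condition $\lambda_0(\xi)=0$ is $(\kappa-1)N\av\xi_0=\kappa(N-1)\av\xi_1$. Together with~\eqref{J2}, it gives
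\begin{gather}
\int\nabla\xi\cdot\nabla g\,d\nu=2\av{\xi g}_0-M\av{(\xi-\tau)\,g}_1\qquad\forall\,g\in\mathcal A\,,\label{mode}\\
N\av\xi_0=-\kappa\,\tau\,,\qquad(N-1)\av\xi_1=-(\kappa-1)\,\tau\,.\label{means}
\end{gather}
We equip $\mathcal Z$ with the positive definite quadratic form
\[
\mathsf q(\xi):=N(N+1)\av{\xi^2}_0-\omega\,\tau^2=N(N+1)\Var\xi+\frac{\kappa D}N\,\tau^2\,.
\]

\subsection{First step: expansion along a zero mode}

We write $f=\mathsf P^{-\beta}$, so that $\mathsf P$ is the ratio of the pressures of $wf$ and $w$. For $\mathsf P\in\mathcal A$ with $\inf\mathsf P>0$, and $b>0$, let
\begin{align*}
\Phi(\mathsf P,b)&:=\frac{E(f)}{2\beta}-\frac{\av{\mathsf P^{-N}}_0}N+\mu\kappa\,b\,\av{\mathsf P^{1-N}}_1-\mu\,b^\kappa\\
&=\frac12\int\frac{|\nabla\mathsf P|^2}{\mathsf P^N}\,d\nu+\Big\langle\frac{\mathsf P^{2-N}}{N-2}-\frac{\mathsf P^{-N}}N\Big\rangle_0+M\Big\langle\frac{b\,\mathsf P^{1-N}}{N-1}-\frac{\mathsf P^{2-N}}{N-2}\Big\rangle_1-\mu\,b^\kappa\,.
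\end{align*}
If $\av{\mathsf P^{-N}}_0=b^\kappa$ and $B=\av{\mathsf P^{1-N}}_1$, then~\eqref{GNf} and the arithmetic-geometric mean inequality give
\begin{equation}\label{Phi}
\Phi(\mathsf P,b)\ge\frac\mu2\,\Big(Q\,b^{\kappa(D-2)/Q}B^{-2\kappa/Q}+2\kappa\,b\,B-D\,b^\kappa\Big)\ge0\,,
\end{equation}
because $Q+2\kappa=D$. Equality holds at $(1,1)$. For $v=(y,\sigma)\in\mathcal A\times\R$, the Hessian of $\Phi$ at $(1,1)$ is
\[
\mathsf H(v)=\int|\nabla y|^2\,d\nu-2\av{y^2}_0+M\av{y^2-2\sigma y}_1-\mu\omega\,\sigma^2\,.
\]
We also define $\ell(v):=N\av y_0+\kappa\sigma$ and, for $\xi\in\mathcal Z$,
\begin{align*}
\mathsf L_\xi(v)&:=\frac N2\int y\,|\nabla\xi|^2\,d\nu+\av{\xi^2y}_0+\frac\sigma2\,\Big(MN\av{\xi^2}_1-\mu\omega\,(\kappa-2)\,\tau^2\Big)\,,\\
24\,\mathsf R_\xi&:=-2(N+1)(N+3)\av{\xi^4}_0+MN(N+1)\av{\xi^4-2\tau\xi^3}_1-\mu\omega\,(\kappa-2)(\kappa-3)\,\tau^4\,.
\end{align*}

\begin{lemma}\label{Lem:Four}
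If $\xi\in\mathcal Z$ and $\ell(v)=\frac12\,\mathsf q(\xi)$, then $\mathcal F_\xi(v):=\frac12\,\mathsf H(v)+\mathsf L_\xi(v)+\mathsf R_\xi\ge0$.
\end{lemma}

\begin{proof}
The first variation of $\Phi$ in the direction $v$ is
\begin{multline*}
\Phi'(\mathsf P,b)\,v=\int\nabla\mathsf P\cdot\nabla(\mathsf P^{-N}y)\,d\nu+\frac N2\int\frac{y\,|\nabla\mathsf P|^2}{\mathsf P^{N+1}}\,d\nu+\Big\langle\frac{1-\mathsf P^2}{\mathsf P^{N+1}}\,y\Big\rangle_0\\
+M\av{(\mathsf P-b)\,\mathsf P^{-N}y}_1+\mu\kappa\sigma\,\big(\av{\mathsf P^{1-N}}_1-b^{\kappa-1}\big)\,.
\end{multline*}
Take $(\mathsf P,b)=(1+\eps\xi,1+\eps\tau)$ and use~\eqref{mode} with $g=\mathsf P^{-N}y$. The terms containing $M$ cancel, and we are left with
\begin{equation}\label{first}
\Phi'(\mathsf P,b)\,v=\frac{N\eps^2}2\int\frac{y\,|\nabla\xi|^2}{\mathsf P^{N+1}}\,d\nu+\eps^2\Big\langle\frac{\xi^2y}{\mathsf P^{N+1}}\Big\rangle_0+\mu\kappa\sigma\,\big(\av{\mathsf P^{1-N}}_1-b^{\kappa-1}\big)\,.
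\end{equation}
By~\eqref{means}, this is $\eps^2\,\mathsf L_\xi(v)+O(\eps^3)$. For $v=(\xi,\tau)$, formula~\eqref{first} gives $\frac d{d\eps}\Phi(1+\eps\xi,1+\eps\tau)$, in which the coefficient of $\eps^3$ is
\[
-\frac{N(N+1)}2\int\xi^2|\nabla\xi|^2\,d\nu-(N+1)\av{\xi^4}_0-\frac{MN(N+1)}6\,\tau\av{\xi^3}_1-\frac{\mu\omega}6\,(\kappa-2)(\kappa-3)\,\tau^4\,.
\]
This coefficient is $4\,\mathsf R_\xi$, by~\eqref{mode} with $g=\xi^3$. Hence, for some constant $c_3$,
\[
\Phi(1+\eps\xi+\eps^2y,\,1+\eps\tau+\eps^2\sigma)=c_3\,\eps^3+\mathcal F_\xi(v)\,\eps^4+O(\eps^5)\,.
\]
Along this curve, $\av{\mathsf P^{-N}}_0-b^\kappa=\eps^2\,(\frac12\mathsf q(\xi)-\ell(v))+O(\eps^3)=O(\eps^3)$. We restore the constraint by adding a constant of order $\eps^3$ to $\mathsf P$, which changes $\Phi$ by $O(\eps^5)$. Then~\eqref{Phi} forces $c_3=0$ and $\mathcal F_\xi(v)\ge0$.
\end{proof}

Let $\mathbf e=(1,1)$. Using $M+\mu\omega=2\kappa/N$, \eqref{means}, and~\eqref{mode} with $g=\xi$, we obtain
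\begin{equation}\label{e}
\ell(\mathbf e)=D\,,\qquad\mathsf H(\mathbf e,v)=-\frac2N\,\ell(v)\,,\qquad\mathsf L_\xi(\mathbf e)=\frac{\mathsf q(\xi)}N\,.
\end{equation}
Lemma~\ref{Lem:Four} with $\xi=0$ therefore shows that
\[
\mathsf H_+(v):=\mathsf H\Big(v-\frac{\ell(v)}D\,\mathbf e\Big)=\mathsf H(v)+\frac{2\,\ell(v)^2}{ND}\ge0\,.
\]

\subsection{Second step: an identity for the average}

Let $\xi_1,\dots,\xi_k\in\mathcal Z$ be orthonormal for $\mathsf q$, with $\tau_i=\tau(\xi_i)$, and set
\[
\xi_a=\sum a_i\,\xi_i\,,\qquad S=\sum\xi_i^2\,,\qquad T=\sum\tau_i^2\,,\qquad\rho=\frac k{D\,(Q+1)}\,,\qquad u=\frac{T-\rho}{N(N+1)}\,.
\]
We use the same second order term $v$ for all $a\in\mathbb S^{k-1}$, namely
\[
v=\gamma\,v_1+c\,\mathbf e\,,\qquad v_1=(S,\sigma)\,,\qquad\gamma=\frac{N+1}{2\,(k+2)}\,,\qquad\sigma=\rho-(\kappa-1)(N+D)\,u\,,
\]
where $c$ is determined by $\ell(v)=\frac12$.

\begin{lemma}\label{Lem:Identity}
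With these notations,
\begin{equation}\label{identity}
\frac{2k}\gamma\Av\mathcal F_{\xi_a}(v)+\frac{2N-k}{2\,(k+2)}\,\mathsf H_+(v_1)+\Var S=\frac{2\rho\,(Q+1-k)}{N(N+1)}-\frac{2\,\omega\,D\,(D-1)}{D-2}\,u^2\,.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell_1=\ell(v_1)$, $\zeta=\sum\tau_i\xi_i$ and $\Theta=\frac{MN}2\av{S^2-2\zeta S}_1$. By~\eqref{sphere},
\begin{equation}\label{A1}
\frac{2k}\gamma\Av\mathsf R_{\xi_a}=-(N+3)\av{S^2}_0+\Theta-\frac{\mu\omega\,(\kappa-2)(\kappa-3)}{2\,(N+1)}\,T^2\,.
\end{equation}
We apply~\eqref{mode} to $\xi_i$ with $g=S\xi_i$ and sum over $i$:
\[
\sum\int S\,|\nabla\xi_i|^2\,d\nu=2\av{S^2}_0-M\av{S^2-\zeta S}_1-\frac12\int|\nabla S|^2\,d\nu\,.
\]
When the last integral is expressed through $\mathsf H(v_1)$, the terms in $\av S_1$ cancel and we get
\begin{equation}\label{A2}
2k\Av\mathsf L_{\xi_a}(v_1)=(N+2)\av{S^2}_0-\Theta-\frac N2\,\mathsf H_+(v_1)+\frac{\ell_1^2}D-\frac{\mu\omega}2\,\big(N\sigma^2+2(\kappa-2)\,T\sigma\big)\,.
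\end{equation}
Next, $\mathsf H(v)=\gamma^2\,\mathsf H_+(v_1)-\frac1{2ND}$ and $cD=\frac12-\gamma\ell_1$. By~\eqref{e},
\begin{equation}\label{A3}
\frac{2k}\gamma\Big(\frac12\,\mathsf H(v)+c\,\mathsf L_{\xi_a}(\mathbf e)\Big)=k\gamma\,\mathsf H_+(v_1)+\frac{k\,(k+2)}{N(N+1)D}-\frac{2k\,\ell_1}{ND}\,.
\end{equation}
The quantity $\Theta$, which has no sign, drops out of the sum of~\eqref{A1}, \eqref{A2} and~\eqref{A3}. This is the reason for the choice of $\gamma$. The left-hand side of~\eqref{identity} is thus equal to $\frac{2k}{N(N+1)D}+W$, where
\begin{gather*}
W=\frac{k^2}{N(N+1)D}-\frac{2k\,\ell_1}{ND}+\frac{\ell_1^2}D-\av S_0^2-\frac{\omega\,V}{N(D-2)}\,,\\
V=N\sigma^2+2(\kappa-2)\,T\sigma+\frac{(\kappa-2)(\kappa-3)}{N+1}\,T^2\,.
\end{gather*}
Orthonormality gives $k=N(N+1)\av S_0-\omega T$, and we have $N(N+1)-\omega=D\,(Q+1)$. Therefore
\[
k=D\,(Q+1)\,\rho\,,\quad T=\rho+N(N+1)\,u\,,\quad\av S_0=\rho+\omega u\,,\quad\ell_1=D\,(\rho-\omega u)\,.
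\]
A substitution yields
\[
V=\frac{(D-1)(D-2)}{N+1}\,\rho^2-2(D-2)\big(N+(\kappa-1)D\big)\,\rho u+N(D-1)\big(\omega(D-2)+2D\big)\,u^2\,.
\]
The coefficient of $\rho u$ in $W$ is then $2\omega D\,(Q+\kappa-N)/N=0$. Using $Q+D=2N$ for the coefficient of $\rho^2$, we arrive at
\[
W=-\frac{2D\,(Q+1)}{N(N+1)}\,\rho^2-\frac{2\,\omega\,D\,(D-1)}{D-2}\,u^2\,.
\]
This proves~\eqref{identity}.
\end{proof}

If $k\le2N$, the three terms on the left-hand side of~\eqref{identity} are nonnegative.

\subsection{Third step: the bound on the nullity and its consequences}

\noindent\emph{Proof of Theorem~\ref{Thm:Nullity}.} Suppose that $\mathcal Z$ contains $k$ orthonormal functions, where $Q+1\le k\le Q+2$. Then $k\le2N$. Since $\omega\ge0$, the right-hand side of~\eqref{identity} is nonpositive, and it is negative unless $k=Q+1$. This proves the first assertion.

If $k=Q+1$, all terms in~\eqref{identity} vanish. So $S$ is a positive constant, and for every $a$, $v$ minimizes $\mathcal F_{\xi_a}$ on $\{\ell=\frac12\}$. The linear form $\mathsf H(v,\cdot)+\mathsf L_{\xi_a}$ is then a multiple of $\ell$. It vanishes at $\mathbf e$ by~\eqref{e}, so it is zero. In particular,
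\[
\mathsf L_{\xi_a}(g,0)=\frac N2\int g\,|\nabla\xi_a|^2\,d\nu+\av{\xi_a^2\,g}_0
\]
is independent of $a\in\mathbb S^{k-1}$ for all $g\in C_c^\infty(X)$. At almost every point, a combination of the quadratic forms $a\mapsto|\nabla\xi_a|^2$ and $a\mapsto\xi_a^2$ with positive coefficients is thus a multiple of $|a|^2$. This multiple is nonzero since $S>0$. Comparing ranks gives $Q+1\le d+1$.\qed

\medskip\noindent\emph{Proof of Theorem~\ref{Thm:Main}.} If $p=1$, Propositions~\ref{Prop:r2} and~\ref{Prop:Reg} show that $\mathcal T$ and $w^{-1}\ker L$ lie in $\mathcal Z_0$, whose dimension is at most $Q-1$. Lemma~\ref{Lem:Count} gives both conclusions.

Let $p>1$ and $h_0=Y_0w/w$. By Proposition~\ref{Prop:Reg}, $\mathcal N$ contains $1$, $h_0$ and $\mathcal T$. The sum is direct, because the map $h\mapsto(\av h_0,\,h(x_0))$, where $x_0$ is a maximum point of $w$, sends $1$ to $(1,1)$, $h_0$ to $(-Q/q,0)$ and $\mathcal T$ to $0$. Since $d<Q$, Theorem~\ref{Thm:Nullity} gives $\dim\mathcal N\le Q+1$, so $\dim\mathcal T\le Q-1$. By Lemma~\ref{Lem:Count}, $w$ is symmetric, and $\mathcal N$ is spanned by $1$, $h_0$ and the translation modes. Finally, $\ker L\subset w\,\mathcal N$, while
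\[
Lw=F(w)-w\,F'(w)\qquad\mbox{and}\qquad L(Y_0w)=2\,F(w)\,.
\]
These two functions are linearly independent if $p<p_\star$. If $p=p_\star$, the only relation between them is $L(\frac{Q-2}2w+Y_0w)=0$. Hence $w$ is non-degenerate.\qed

\medskip\noindent\emph{Proof of Theorem~\ref{Thm:All}.} By Lemma~\ref{Lem:Count}, symmetry follows from $\dim\mathcal T\le Q+1$. For $r=2$, this estimate and the bound on $\ker L$ are given by Propositions~\ref{Prop:r2} and~\ref{Prop:Reg}. It remains to consider~\eqref{family} with $0<\kappa<1$. Both averages vanish on $\mathcal T$, so $\mathcal T\subset\mathcal Z$ and $\tau=0$ on $\mathcal T$. If $\dim\mathcal T\ge Q+2$, we apply~\eqref{identity} with $k=Q+2$ and $T=0$. The right-hand side is
\[
\frac{2\rho}{N(N+1)}\Big(-1+\kappa\,(1-\kappa)\,\frac{D-1}{D-2}\,\frac{Q+2}{Q+1}\,\frac1{N(N+1)}\Big)\,,
\]
which is negative because $D\ge N\ge Q\ge6$. This is a contradiction.\qed

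\section{Regularity and comparison estimates}\label{Sec:Reg}

No decay rate is needed in the previous sections, only a comparison of the zero modes with $w$ itself.

\begin{proposition}\label{Prop:Reg}
Let $w$ be an extremal function on $\G$. Up to a sign, $w$ is positive. It is smooth and tends to $0$ at infinity. If it is normalized by~\eqref{EL}, the following holds.
\begin{enumerate}
\item[(i)] Under~\eqref{family}, $\mathcal N$ contains $\mathcal T$, $h_0=Y_0w/w$ and $w^{-1}\ker L$. Both averages vanish on $\mathcal T$, and $\av{h_0}_0=-Q/q$.
\item[(ii)] In the two cases of Section~\ref{Sec:Strategy}, $\mathcal Z_0$ contains $\mathcal T$ and $w^{-1}\ker L$, and the powers of its elements belong to $\mathcal A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Regularity and positivity.} After normalization, $w$ and $|w|$ are weak solutions of~\eqref{EL}, with $F$ extended as an odd function. The Brezis-Kato and Moser iterations~\cite{BK,GV1}, applied on the left translates of a ball, show that $w$ is bounded and tends to $0$ at infinity. It is continuous by subelliptic regularity~\cite{Folland}. For all large $j$ we have $F(|w|)\ge-j\,|w|-e^{-j}$, so that Duhamel's formula gives
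\[
|w|\ge e^{-j/2}\,e^{\Delta/2}|w|-e^{-j}\,.
\]
The heat kernel is positive, so at any given point the right-hand side is positive for large $j$. Hence $w$ does not vanish, and it is smooth by bootstrapping. The elements of $\ker L$ are smooth as well.

We shall use the following observation. Let $\phi\in\mathrm H$ be smooth, $h=\phi/w$, and let $g$ be a Lipschitz function of $h$ whose derivative has compact support. Since $w\nabla h=\nabla\phi-h\nabla w$, the functions $wg$ and $\phi g$ belong to $\mathrm H$, and
\begin{equation}\label{ratio}
\int w^2\,\nabla h\cdot\nabla g=\int\nabla\phi\cdot\nabla(wg)-\int\nabla w\cdot\nabla(\phi g)\,.
\end{equation}
If $h$ is bounded, then $w\nabla h\in\mathrm L^2$ and~\eqref{ratio} holds for all bounded $g\in\mathcal A$.

Let $Y$ be a generator of $\G\rtimes U_J$. In case (i) we also allow $Y=Y_0$. The function $w_\eps=w\circ e^{\eps Y}$ is extremal and solves $-\Delta w_\eps=c_\eps F(w_\eps)$, where $c_\eps=e^{2\eps}$ if $Y=Y_0$ and $c_\eps=1$ otherwise. In Steps 2 and 3 we prove that, for $q>2$, $\eps$ small and $\phi\in\ker L$,
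\begin{equation}\label{compare}
|w_\eps-w|\le C\,|\eps|\,w\qquad\mbox{and}\qquad|\phi|\le C\,w\,.
\end{equation}
Both estimates are clear on any fixed compact set $\Omega$.

\smallskip\noindent\emph{Step 2: The case $2<r<q<2^*$.} Take $\Omega$ so large that $w$ and $w_\eps$ are small outside $\Omega$. There,
\[
-\Delta(\lambda w)-c_\eps F(\lambda w)=\lambda\,w^{r-1}\Big(c_\eps\lambda^{r-2}-1-(c_\eps\lambda^{q-2}-1)\,w^{q-r}\Big)
\]
has the sign of $\lambda-1$ if $\lambda=\lambda_\pm:=1\pm C|\eps|$, with $C$ large and $\eps$ small. As $F$ is decreasing near $0$, testing with $(w_\eps-\lambda_+w)_+$ and $(\lambda_-w-w_\eps)_+$ shows that these two functions vanish. Likewise, $Lw\ge0$ and $F'(w)\le0$ outside $\Omega$, and we test with $(\pm\phi-Cw)_+$.

\smallskip\noindent\emph{Step 3: The cases $r=2<q$ and $q=2^*$.} By~\eqref{GNf} or~\eqref{r2}, the Sobolev inequality
\[
\av{|f|^q}_0^{2/q}\le\mathcal E(f)+\av{f^2}_0
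\]
holds on $\mathcal A$. By~\eqref{ratio}, $h=\phi/w$ solves $\mathcal E(h,g)=(q-2)\av{hg}_0$ for truncated powers $g$ of $h$. It is therefore bounded, by Moser's iteration.

After multiplying $w_\eps$ by $1+O(\eps)$ if $Y=Y_0$, we may assume that $c_\eps=1$. Then $h=w_\eps/w-1$ solves $\mathcal E(h,g)=\av{Vhg}_0$ with $|V|\le C\,(1+|h|^{q-2})$, and $\av{|h|^q}_0\to0$ as $\eps\to0$. Because of this smallness, the Brezis-Kato and Moser iterations give $\sup|h|\le C\av{h^2}_0^{1/2}$ with $C$ independent of $\eps$. Hence
\[
\sup|h|\le C\sup_\Omega|h|+C\,\av{1_{\G\setminus\Omega}}_0^{1/2}\,\sup|h|\,,
\]
and~\eqref{compare} follows for $\Omega$ large.

\smallskip\noindent\emph{Step 4: Conclusion for $q>2$.} Let $f_\eps=w_\eps/w$. By~\eqref{compare} and~\eqref{ratio} with $g=f_\eps-1$, the functions $(f_\eps-1)/\eps$ are bounded, uniformly and in energy. They converge locally to $Yw/w$, which is thus in $\mathcal A$. In case (ii) we pass to the limit in~\eqref{ratio} and get $Yw/w\in\mathcal Z_0$. The inclusion $w^{-1}\ker L\subset\mathcal Z_0$ follows directly from~\eqref{ratio}.

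In case (i) we divide $\mathcal J'[f_\eps]=0$ by $\eps$ and get $Yw/w\in\mathcal N$. The averages are obtained by differentiating $\int w_\eps^q$ and, if $p<p_\star$, $\int w_\eps^r$. In the latter case $\av{h_0}_1=-Q/r\ne\av{h_0}_0$. If $h\in w^{-1}\ker L$, then~\eqref{J2} reduces to $\mathcal J''(h,g)=\lambda_0(h)\av g_0-M\lambda_1(h)\av g_1$. This vanishes for $g=1$ and for $g=h_0$, hence for all $g$.

\smallskip\noindent\emph{Step 5: The logarithmic case.} Cut-off functions with bounded gradient show that compactly supported functions are dense in $\mathcal A$ for the norm $(\mathsf E(f)+\av{f^2})^{1/2}$. For these functions,~\eqref{gslog} follows from~\eqref{EL} and implies $\av{f^2|\log w|}\le\mathsf E(f)+C\av{f^2}$. So~\eqref{gslog} extends to $\mathcal A$, which justifies~\eqref{log}.

Outside a compact set $\Omega$, both $w$ and $w_\eps$ are less than $e^{-2}$, and $F'\le-1$ on $(0,e^{-2})$. We test the equation for $w_\eps-w$ with $w_\eps-w$ times a cut-off and obtain
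\[
\int(w_\eps-w)^2\le C\int_\Omega(w_\eps-w)^2=O(\eps^2)\,.
\]
Thus $Yw\in\mathrm L^2$. Now let $\phi\in\mathrm L^2$ be any solution of $L\phi=0$, and $h=\phi/w$. Then $\mathsf E(h,g)=\av{hg}$ for compactly supported $g$, and $\mathsf E(h)<\infty$ by Caccioppoli's inequality. By~\eqref{log}, $\mathsf E$ satisfies a logarithmic Sobolev inequality, so its eigenfunctions have moments of all orders by hypercontractivity~\cite{Gross}. Testing with truncations of $h^{2j-1}$ gives $\mathsf E(h^j)<\infty$ for all $j$. This completes the proof.
\end{proof}

The existence of extremal functions has not been used. It is proved in~\cite{Vassilev} for $q=2^*$ and in~\cite{RTY} for $r=2$. In the other cases it follows from the usual concentration-compactness argument, applied to the constrained problem in the proof of Lemma~\ref{Lem:Count}. Indeed, as a function of $m=\int|w|^q$, the infimum is $C\,m^\alpha$ with $\alpha\in(0,1)$, or $C\,m-\frac14\,m\log m$ in case~\eqref{LS}, and is therefore strictly subadditive.

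\end{document}
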